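\documentclass[12pt,reqno,oneside]{amsart}
\usepackage[a4paper,width=15cm,height=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The interlacement shape at low intensity]{On the limit shape of the three-dimensional interlacement set at low intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\v Cern\'y and Popov proved that large balls in the internal distance on the interlacement set $\I^u$ have a deterministic shape $D_u$. They asked whether $D_u$ becomes round as $u\to0$, and how large it is. We answer both questions on $\Z^3$: the set $u^{1-2\theta}D_u$ converges to a Euclidean ball, where $\theta\in(1/2,5/6]$ is the growth exponent of the graph distance on the trace of a simple random walk.
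\end{abstract}
\maketitle

\section{Introduction and the results}

This paper concerns the internal (chemical) distance on the interlacement set when the intensity is small. Our aim is to identify the shape and the size of large balls in this distance.

The random interlacement \cite{Szn10} is a Poisson cloud of doubly infinite simple random walk trajectories on $\Z^d$, $d\ge3$, with intensity proportional to $u>0$. The visited sites form a connected set $\I^u$. Let $\rho_u$ be the graph distance on $\I^u$ and, given $0\in\I^u$, let $\Lambda^u(n)$ be the $\rho_u$-ball of radius $n$ around $0$. \v Cern\'y and Popov \cite[Theorem 1.1]{CP} proved that there is a norm $\sigma_u$, with unit ball $D_u$, such that for every $\eps>0$, almost surely for large $n$,
\begin{equation}\label{shape}
(1-\eps)nD_u\cap\I^u\subset\Lambda^u(n)\subset(1+\eps)nD_u .
\end{equation}
Their proof does not identify $D_u$. In \cite[Remark 1.2]{CP} they ask whether it approaches a Euclidean ball as $u\to0$, and what its size is. Our main result answers both questions in dimension three. We write $|\cdot|$ for the Euclidean norm.

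\begin{theorem}\label{t:main}
Let $d=3$. There are $\theta\in(1/2,5/6]$ and $\kappa\in(0,\infty)$ such that
\[
\lim_{u\to0}\ \sup_{|x|=1}\big|u^{2\theta-1}\sigma_u(x)-\kappa\big|=0 .
\]
In particular, for every $\eps>0$ and all small enough $u$, \eqref{shape} holds with the Euclidean ball of radius $\kappa^{-1}u^{2\theta-1}$ in place of $D_u$.
\end{theorem}

\begin{remark}
There are two conventions for turning a family of paths into a graph, which we call its \emph{trace}. One may join all neighbouring visited sites, as in \cite{CP}, or keep only the traversed edges, as in \cite{HPR}. All our results hold for both. The exponent $\theta$ is the same, while $\kappa$ may differ.
\end{remark}

The earlier results on these questions are for $d\ge5$ and traversed edges. Hern\'andez-Torres, Procaccia and Rosenthal \cite{HPR} showed that $c_\eps u^{-1/2+\eps}\le\sigma_u(x)/|x|\le Cu^{-1/2}$ for small $u$. Very recently, Hern\'andez-Torres, Li, Procaccia and Shiraishi \cite{HLPS} proved that the normalised shape becomes Euclidean. They pose isotropy for $d=3,4$ as their Open problem~3, and Theorem~\ref{t:main} solves its three-dimensional part. We do not treat $d=4$, and we do not determine the numerical value of $\theta$.

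On $\Z^3$, a ball of radius $1/u$ is visited by a number of trajectories of order one. The key technical step is therefore to understand the distance on the trace of finitely many walks. Let $a(n)$ be the expected distance between the endpoints of an $n$-step simple random walk on $\Z^3$, measured in its trace. Take $k$ independent $n$-step walks $X^1,\dots,X^k$ such that $X^i_0/\sqrt n$ converges. Parametrise them by $\mathbb T=\{1,\dots,k\}\times[0,1]$, setting $X^{(n)}_{(i,t)}=X^i_{tn}/\sqrt n$. Then $X^{(n)}$ converges in law to a family $W$ of independent Brownian motions. For $s,t\in\mathbb T$, let $\dd_n(s,t)$ be the distance between the corresponding sites in the joint trace, divided by $a(n)$.

Pseudometrics take values in $[0,\infty]$, and their convergence means uniform convergence of $\dd/(1+\dd)$. The \emph{gluing} of pseudometrics given on the $k$ components of $\mathbb T$ is the largest pseudometric on $\mathbb T$ that is bounded by them and vanishes whenever $W_s=W_t$.

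\begin{theorem}\label{t:walk}
\textup{(i)} The pair $(X^{(n)},\dd_n)$ converges in law to $(W,\Psi(W))$. For $k=1$, $\Psi$ is a measurable function of the increments of $W$ that does not depend on the convention. For general $k$, $\Psi(W)$ is the gluing of $\Psi(W^1),\dots,\Psi(W^k)$. Almost surely, $\Psi(W)$ is continuous and vanishes exactly on the pairs with $W_s=W_t$. For every orthogonal matrix $O$ we have $\Psi(OW)=\Psi(W)$ a.s.

\textup{(ii)} For some $\theta\in(1/2,5/6]$, the ratio $a(n)/n^\theta$ has a positive finite limit.
\end{theorem}

For a Brownian analogue of this distance, in which intersecting time blocks are adjacent, an exponent and subsequential limits with a gluing formula were obtained by Shiraishi \cite{Shi26}; see also B\"aumler and Hutchcroft \cite{BH}. We need the lattice distance, whose subsequential limits could remember the lattice, and we do not use these results.

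The main difficulty is that three-dimensional walks intersect on all scales. A geodesic is thus a sparse subset of the trace, and it might use only atypical parts of it. We exclude this by an analogue of Kesten's pattern theorem \cite{Kes}: \emph{every} long path in the trace passes through any prescribed local configuration of positive probability. Its source is the fact that the trace lies in a nearly critical level set of the Gaussian free field, and so is destroyed by sparse random holes.

Section~\ref{s:prel} collects notation and standard tools. Section~\ref{s:holes} deals with random holes, and Section~\ref{s:pattern} with patterns. The two parts of Theorem~\ref{t:walk} are proved in Sections~\ref{s:limit} and~\ref{s:power}, and Theorem~\ref{t:main} in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prel}

From now on $d=3$. We write $B(x,r)$ for closed Euclidean balls, $B(r)=B(0,r)$, and $\partial$ for the inner boundary. Let $X$ be a simple random walk, $X[I]$ its part with times in $I$, and $H_V$ the entrance time of $V$. An \emph{excursion} from $V$ to $V'$ runs from an entrance into $V$ until the next visit to $V'$. We denote by $g$, $\capa V$ and $\bar e_V$ the Green function, the capacity and the normalised equilibrium measure. The number of interlacement trajectories that hit a finite set $V$ is Poisson with mean $u\capa V$. After their entrance, they are independent walks started from $\bar e_V$.

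We use freely the Harnack inequality, the local central limit theorem and the usual estimates on $g$ and on hitting balls, see \cite{LL}. In particular, if $V\cup\{z\}\subset B(x,r)$, then
\begin{equation}\label{hit}
P_z[X\text{ hits $V$ within $Cr^2$ steps, before leaving }B(x,Cr)]\ge c\capa(V)/r .
\end{equation}
For $Q=B(x,r)$, $y\in\partial Q$, $\Lambda\ge3/2$ and $|z-x|\ge\Lambda r$, we have $\bar e_Q(y)\le Cr^{-2}$ and
\begin{equation}\label{entr}
c\,\bar e_Q(y)\le P_z[X_{H_Q}=y\mid H_Q<\infty]\le(1+C/\Lambda)\,\bar e_Q(y).
\end{equation}
Moreover,
\begin{equation}\label{range}
P[\capa X[0,n]\le\sqrt n/\lambda]+P[\diam X[0,n]\ge\lambda\sqrt n]\le Ce^{-c\lambda^2}.
\end{equation}
For the first term, $E\sum_{i,j\le m}g(X_i,X_j)\le Cm^{3/2}$ gives $P[\capa X[0,m]\ge c\sqrt m]\ge1/2$, and one applies this to $c'\lambda^2$ disjoint time intervals.

Let $d_I(s,t)$ be the distance between $X_s$ and $X_t$ in the trace of $X[I]$, and set
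\[
\Delta(I)=\max_{[s,t]\subset I}d_{[s,t]}(s,t),\qquad b(n)=E\Delta([0,n])\ge a(n)\ge c\sqrt n .
\]
Both $\Delta$ and $b$ are monotone and subadditive. Restarting the walk whenever $\Delta$ reaches $2b(n)$ and using Markov's inequality, we get
\begin{equation}\label{tail}
P[\Delta([0,n])\ge3jb(n)]\le2^{-j},\qquad j=1,2,\dots
\end{equation}

The next lemma says that walks which come close do intersect. It is a version of the familiar hittability estimates of \cite{Law96}.

\begin{lemma}\label{l:glue}
There is $c_0>0$ such that, for $k$ independent walks with arbitrary starting points and $n^{-1/2}\le\eta\le1$, the following holds with probability at least $1-C(k)\eta^{c_0}$. Whenever $s,t\le n$ and $|X^i_s-X^j_t|\le\eta\sqrt n$, there are $s',t'\le n$ with $|s-s'|,|t-t'|\le\eta^{c_0}n$ and $X^i_{s'}=X^j_{t'}$.
\end{lemma}

\begin{proof}
Let $\eta$ be small. We claim that with probability $1-C\eta$, for every $s\le n$, an independent walk started in $B(X_s,\eta\sqrt n)$ hits $X[s,s+\eta^{1/2}n]$ within $\eta^{1/2}n$ steps, except with probability $\eta^{c_1}$. Put $r_j=2^j\eta^{4/5}\sqrt n$ for $j\le J=\frac12\log_2(1/\eta)$. By \eqref{range}, it suffices to treat the multiples $s$ of $\eta^2n$ and starting points in $B(X_s,r_0)$.

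Let $V_0=X[s,s+r_0^2]$ and $V_j=X[s+r_{j-1}^2,s+r_j^2]$. Call $j$ good if $\capa V_j\ge r_j/\lambda$ and $V_j\subset B(X_s,\lambda r_j)$. The $V_j$ are independent up to translations, and
\[
\sum_jr_j^{-1}\max_{y\in V_j}|y-X_s|\le2\sum_jr_j^{-1}\diam V_j .
\]
By \eqref{range} and Chernoff's bound, for a large constant $\lambda$, half of the indices are good with probability $1-\eta^3$. Keep $cJ$ good indices with large constant gaps, and apply \eqref{hit} to them in increasing order. This proves the claim, with some $c_1<1$.

Cut time into blocks of length $\delta n$, where $\delta=\eta^{c_1/4}$. Take a block $I$ of $X^i$ and a block $I'$ of $X^j$, where $i\ne j$ or $I'$ is at least three blocks later. Stop $X^j$ when it first comes within $\eta\sqrt n$ of $X^i[I]$ during $I'$, and apply the claim. A union bound over the pairs of blocks produces $s',t'$, provided $s,t\le(1-2\delta)n$. If $i=j$ and $|s-t|\le\delta^{1/2}n$, take $s'=t'=s$. Finally, except with probability $C\delta^{c}$, the last $2\delta n$ steps of each walk stay within $\delta^{2/5}\sqrt n$ of its endpoint, while the other walks and (by time reversal) its own first $(1-\delta^{1/2})n$ steps stay twice as far from it. Then no other pairs $s,t$ occur.
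\end{proof}

Let $\varphi$ be the Gaussian free field on the cable graph of $\Z^3$, in which edges are replaced by segments, with covariance $g$ on the vertices. We need three published facts.
\begin{itemize}
\item[(F1)] There is a coupling of $\varphi$ with an independent pair, consisting of the interlacement at level $u$ and a free field $\varphi'$, such that $\varphi+\sqrt{2u}$ is positive on the interlacement set of the cable graph (which contains all traversed edges) and on all clusters of $\{\varphi'\ne0\}$ meeting it, and equals $\varphi'$ elsewhere. See \cite{Lup,Szn16} and \cite[Theorem 1.1]{DPR}.
\item[(F2)] For $h\ge0$, the cluster of a given vertex in $\{\varphi>h\}$ has capacity at least $t$ with probability at most $Ct^{-1/2}e^{-h^2t/2}$. This follows from the exact law in \cite[Theorem 1.1]{DPR}. By (F1), the corresponding bound for $\{\varphi>-h\}$ is $C(t^{-1/2}+h)$.
\item[(F3)] If $\varphi''$ is the free field with zero boundary values in a ball, then $|\varphi|$ stochastically dominates $|\varphi''|$. Given $|\varphi''|$, the signs of the clusters of $\{\varphi''\neq0\}$ are independent and symmetric. Both follow from the loop soup representation in \cite{Lup}.
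\end{itemize}

Constants $c,C$ may change from line to line and depend only on the parameters declared fixed. We omit integer parts when they play no role.

\section{Random holes}\label{s:holes}

Take integers $r,K$, and let
\[
S=B(Kr),\qquad S'=B(4Kr)^c,\qquad\mathbb L=\{x\in r\Z^3:2Kr\le|x|\le3Kr\}.
\]
Assume $|X_0|\ge8Kr$. A \emph{crossing} is a path from $S$ to $S'$ in the trace of $X[0,\infty)$. A \emph{hole} at $x\in\mathbb L$ is the ball $B(x,10r)$.

\begin{proposition}\label{p:holes}
For every $A$ there is $C$ such that the following holds for $K\ge C$ and $r\ge K^C$. Put a hole at each site of $\mathbb L$ with probability $q_0=K^{-1/10}$, independently of the other sites and of $X$. Then the probability that some crossing avoids all the holes is at most $K^{-A}$.
\end{proposition}

The proof trades the holes for a change of level of the free field. A differential inequality between the free field and Bernoulli noise was used, for another purpose, in \cite{DGRSY}.

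\begin{proof}
Let $H$ be the set of centres of the holes and $t=K^{4/5}r$. For $z\in\mathbb L$ with $\big||z|-5Kr/2\big|\le2r$, put
\[
U_z=B(z,Kr/4)\setminus\bigcup_{x\in H}B(x,4r).
\]
Let $\mathcal F_z$ be the event that $B(z,4r)\subset U_z$ and that the \emph{traversed} edges contain a connected subset of $U_z$ of capacity at least $t$, whose part $V$ in $B(z,2r)$ has capacity at least $K^{-1/10}r$.

\emph{Step 1: reduction to $\mathcal F_z$.} Let $n=K^{2A+4}r^2$, and cut $[0,n]$ into blocks of length $K^{-1/10}r^2$. Except with probability $CK^{-A-1}$, the walk does not visit $B(4Kr)$ after time $n$, each block has diameter at most $r/2$ and capacity at least $K^{-1/10}r$, and Lemma~\ref{l:glue} applies with $\eta=n^{-1/2}$. Since $r\ge K^C$, the time $\eta^{c_0}n$ is shorter than a block.

Suppose a crossing avoids the holes. It passes within $r$ of some $z$ as above; follow it from there to distance $Kr/8$. The blocks meeting this subpath, together with their neighbours in time, are connected through traversed edges and stay within $r$ of the subpath. Among them we can choose $cK$ blocks such that the $i$th and the $j$th are at distance at least $|i-j|r$. The average of their normalised equilibrium measures has energy at most $C(K^{1/10}+\log K)/(Kr)\le1/t$. Hence $\mathcal F_z$ occurs. It remains to show that $P[\mathcal F_z]$ decays faster than any power of $K$.

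\emph{Step 2: passing to the free field.} Let $\cA(h,H)$ be the event that the vertices of the cluster of $z$ in $\{\varphi+h>0\}\cap U_z$ have capacity at least $t$. Let $\Gamma(h,q)$ be its probability when $H$ has density $q$. With $u=1/(Kr)$ and $h_0=\sqrt{2u}$, we claim that
\begin{equation}\label{seed}
\Gamma(h_0,q_0)\ge cK^{-1/20}r^{-1/2}P[\mathcal F_z].
\end{equation}
With probability at least $c$, some interlacement trajectory enters $B(4Kr)$. So by \eqref{entr}, the interlacement satisfies $\mathcal F_z$ with probability at least $cP[\mathcal F_z]$. By (F1), it is then enough to join $z$ to $V$ in $\{\varphi'\ne0\}\cap B(z,4r)$.

By (F3), we may replace $\varphi'$ by the field $\varphi''$ in $B(z,3r)$. Put $Y=\sum_y\bar e_V(y)\varphi''_y$. If $z$ is not joined to $V$, flipping the sign of its cluster does not change $Y$. As in \cite{Lup}, the connection probability is therefore at least
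\[
E[\operatorname{sgn}\varphi''_z\operatorname{sgn}Y]=\tfrac2\pi\arcsin\operatorname{corr}(\varphi''_z,Y)\ge c\sqrt{\capa V}/r,
\]
because the covariance is at least $c/r$ and $\operatorname{Var}Y\le1/\capa V$. This gives \eqref{seed}.

\emph{Step 3: a differential inequality.} Let $f_x(y)=\prod_{i=1}^3(1-|y_i-x_i|/r)_+$. These functions have Dirichlet energy at most $Cr$, and $\sum_{x\in\mathbb L}f_x=1$ on $B(z,Kr/4)$. Let $Z_x$ be the Dirichlet product of $f_x$ and $\varphi$. It is centred Gaussian, with variance at most $Cr$ and $E[Z_x\varphi_y]=f_x(y)$. In particular, it is independent of the event $\cA_x=\cA(h,H\cup\{x\})$, which is contained in $\cA=\cA(h,H)$. The Cameron--Martin and Russo formulas give
\[
\partial_h\Gamma=\sum_xE[Z_x;\cA]=\sum_xE[Z_x;\cA\setminus\cA_x],\qquad
\sum_xP[\cA\setminus\cA_x]\le-\partial_q\Gamma .
\]
For $h\le h_0$, the Cameron--Martin formula and (F2) also give
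\[
E[e^{Z_x/\sqrt r};\cA]\le C\,\Gamma(h+r^{-1/2},0)\le Cr^{-1/2}.
\]
Take $\lambda=K^{1/10}$ and split according to whether $Z_x\le\lambda\sqrt r$. We obtain
\[
\partial_h\Gamma\le-\lambda\sqrt r\,\partial_q\Gamma+CK^3\lambda e^{-\lambda}.
\]
Integrating along a line,
\[
\Gamma(h_0,q_0)\le\Gamma\big(h_0-q_0/(\lambda\sqrt r),0\big)+CK^3e^{-\lambda}r^{-1/2}.
\]
Here $h_0-q_0/(\lambda\sqrt r)\le-\frac12K^{-1/5}r^{-1/2}$. By (F2), the first term on the right is at most $Cr^{-1/2}\exp(-K^{2/5}/8)$. Now \eqref{seed} yields $P[\mathcal F_z]\le CK^4\exp(-K^{1/10})$.
\end{proof}

\section{Patterns along paths}\label{s:pattern}

A \emph{pattern} of length $n$ is a set $\cP$ of $n$-step paths which is invariant under translations and time reversal. Its probability is $P[X[0,n]\in\cP]$. An \emph{occurrence} is a piece $X[t,t+n]\in\cP$. A path \emph{$\eps$-traverses} this occurrence if it has a subpath which lies in the trace of $X[t,t+n]$ and joins $X[t,t+\eps n]$ to $X[t+n-\eps n,t+n]$, in either direction.

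\begin{proposition}\label{p:pattern}
Fix $p,\eps\in(0,1/2)$ and $A\ge1$. There is $C$ such that, for $K\ge C$, $n\ge K^C$ and every pattern $\cP$ of length $n$ and probability at least $p$, the following holds with probability at least $1-K^{-A}$. Every path in the trace of $X[0,\infty)$ that has diameter at least $K\sqrt n$ and meets $B(X_0,K^A\sqrt n)$ $\eps$-traverses an occurrence of $\cP$ of diameter at most $C\sqrt n$.
\end{proposition}

The proof follows the scheme of Aizenman and Grimmett \cite{AG}. We gradually replace the holes of Section~\ref{s:holes} by holes that cannot be reached without traversing $\cP$. To do so, we rebuild the walk around a pivotal hole, at a cost that must be a small power of $K$. This rules out leading all the nearby strands to the hole. We therefore reorder the pieces of the walk so that only five connections need to go there.

We first construct the new connections. Let $r=\lceil\sqrt n\rceil$, and write $B_R$ for balls around a fixed site $x$. The \emph{weight} of a family of paths is $6^{-\text{total length}}$.

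\begin{lemma}\label{l:conn}
There are $\Lambda=\Lambda(p,\eps)$ and an absolute constant $C_1$ with the following property. Fix $k$, let $\delta\le1/100$, and let $n$, $R/r$ and $\delta R$ be large. Take $k$ ordered pairs of points of $\partial B_R$, called tips, with all tips at mutual distance at least $2\delta R$. Declare at most five pairs special. Consider the families of $k$ paths, one joining each pair, such that:
\begin{itemize}
\item[(i)] The special paths have a connected trace, and each is cut into two halves at a point of $B_{10r}$. These halves and the other paths are called strands.
\item[(ii)] Outside $B_{10r}$, distinct strands are at distance more than $1$. Each strand lies in $B_{R-3}$, except within distance $\delta R$ of its own tips.
\item[(iii)] Every path from $B_{10r}$ to $B_{\Lambda r}^c$ in the trace of the family $\eps$-traverses an occurrence of $\cP$ contained in $B_{\Lambda r}$.
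\end{itemize}
These families have total weight at least $c\,\delta^C(r/R)^{C_1}R^{-k}$, where $c,C$ depend on $k,p,\eps$.
\end{lemma}

\begin{proof}
Take $x=0$ and fix ten distinct unit vectors $v_i$. To each tip $y$ attach an independent uniform point $p_y\in B_{R/2}$. Join an ordinary pair by the polygon $y,p_y,p_{y'},y'$. Join a special tip to the centre by the polygon $y,p_y,Rv_i/4,0$, using a different $i$ for each such tip. For small $c=c(k)$, the following three properties hold together with probability at least $1/2$, and we fix such a choice.
\begin{itemize}
\item For any two tips, the unit vectors along $p_y-y$, $p_{y'}-y'$ and $y-y'$ have determinant at least $c$ in absolute value.
\item Two segments of different polygons are at distance at least $cR$, unless both start at tips or both end at $0$.
\item The segments not ending at $0$ avoid $B_{cR}$.
\end{itemize}
By the first property, the points at distances $t,t'$ along two initial segments are at least $c'(\delta R+t+t')$ apart. Hence the polygons have disjoint tubes, of width $c''(\delta R+t)$ at distance $t$ from the tips, which near $0$ are cones of an absolute aperture. Down to radius $r$, each tube is a chain of at most $C(k)\log(1/\delta)+C'\log(R/r)$ overlapping balls, with $C'$ absolute. A walk follows the chain at a constant cost per ball. In the last ball, the paths that end exactly at the tip have weight at least $c/(\delta R)$.

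Inside $B_{5r}$, the first special path produces a set of capacity $cr$ near $0$, and the others hit it, at a constant cost by \eqref{hit} and \eqref{range}.

It remains to insert the pattern in each cone; let $v$ be its direction. Brownian motion does not hit a given line at positive times. Hence, with probability at least $p/2$, an $n$-step walk $w$ belongs to $\cP$, has diameter at most $Cr$, and satisfies the following: $w[\eps n,n]$ is at distance at least $cr$ from the line $w_0+\mathbb Rv$, and $w[0,n-\eps n]$ is at distance at least $cr$ from $w_n+\mathbb Rv$. Choose $\Lambda$ much larger than $C$. Let the strand approach the point $\Lambda rv/2$ in a thin tube around the axis of the cone, then perform such a $w$, and then continue in the same direction in a thin tube around $w_n+\mathbb Rv$. This has a constant cost. The parts before and after $w$ are not adjacent to each other, and they can be adjacent to $w$ only along its first and last $\eps n$ steps, respectively. So a path from one part to the other $\eps$-traverses $w$, which gives (iii).
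\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pattern}]
A path as in the statement crosses one of polynomially many translates of the annulus of Section~\ref{s:holes}, with $K/100$ in place of $K$ and with centre far enough from $X_0$. Since $A$ is arbitrary, we may work in the setting of that section. We bound by $CK^{-A}$ the probability that some crossing traverses no occurrence of diameter at most $2\Lambda r$.

\emph{Step 1: interpolation.} Call $x\in\mathbb L$ \emph{guarded} if the trace of $X$ has property (iii) of Lemma~\ref{l:conn} around $x$. Independently, give each site a first mark with probability $q$ and a second mark with probability $s$. Put holes at the sites with a first mark and at the guarded sites with a second mark. Let $\Gamma(q,s)$ be the probability that some crossing avoids the holes. A crossing that traverses no occurrence avoids the holes at all guarded sites, so it suffices to bound $\Gamma(0,K^{-1/20})$.

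Call $x$ \emph{pivotal} if, the other holes being kept, a crossing avoiding the holes exists without the hole at $x$ but not with it. We will show that, for $q,s\le K^{-1/20}$,
\begin{equation}\label{AG}
P[x\text{ pivotal}]\le\tfrac12K^{1/20}P[x\text{ pivotal and guarded}]+CK^{-A-3}.
\end{equation}
By Russo's formula,
\[
-\partial_q\Gamma\le\sum_xP[x\text{ pivotal}],\qquad
-\partial_s\Gamma\ge\tfrac12\sum_xP[x\text{ pivotal and guarded}].
\]
Integrating from $(K^{-1/10},0)$ to $(0,K^{-1/20})$ along a line gives $\Gamma(0,K^{-1/20})\le\Gamma(K^{-1/10},0)+CK^{-A}$, and Proposition~\ref{p:holes} finishes the proof. It remains to prove \eqref{AG} for a fixed $x$.

\emph{Step 2: choice of radii.} Fix $\nu=1/(200(1+C_1))$. Let $N(R,R')$ be the number of excursions from $B_R$ to $B_{R'}^c$, so that $P[N(R,R')>j]\le(CR/R')^j$. We look for radii in $[K^\nu r,K^{2\nu}r]$, with $2R\le R'\le R''/4$, such that
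\begin{itemize}
\item[(a)] there is no mark in $B_{2R''}\setminus B_{R/2}$;
\item[(b)] $N(R,R'')=N(2R',R'')$;
\item[(c)] $N(R,R')\le k_0$.
\end{itemize}
In this step $k_0,k_1,k_2$ depend only on $A$, we discard events of probability $CK^{-A-3}$, and ranges of radii are divided on the logarithmic scale.

The mean number of marks in $B_{K^{2\nu}r}$ is at most $CK^{-1/50}$, so there are at most $k_1$ of them. Divide the range of radii into $k_1+1$ equal parts. Choose one without marks, and let $2R''$ be its upper end. On the lower half of this part, the monotone function $N(\cdot,R'')$ is at most $k_2$. It is therefore constant on one of $k_2+1$ equal subdivisions of that half, say $[R_0,2R']$. For any fixed $M$ and large $K$, conditions (a)--(c) then hold for all the radii $R=4^iR_0$, $1\le i\le M$, with $k_0$ independent of $M$.

\emph{Step 3: separation.} Let $\delta=K^{-\nu'}$, with $\nu'>0$ to be chosen in terms of $k_0$. Cover $\partial B_R$ by $O(\delta^{-2})$ balls of radius $\delta R$, centred on it and with bounded overlap. The concentric balls of radius $4\delta R$ are called \emph{cells}. A \emph{touch} of a cell $Q$ is a piece of the walk with one endpoint in $Q$, the other outside $B_{2R}$, and all intermediate points in $B_{2R}\setminus(B_R\cup Q)$. We require also that
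\begin{itemize}
\item[(d)] no cell has two touches.
\end{itemize}

From any starting point, the expected number of touches of a given cell is $O(\delta)$, and that of all cells together is $O(1)$. To see this, consider the two directions separately. The number of excursions from $Q$ to the outside of its double has a geometric tail. After each, the walk leaves $B_{2R}$ before hitting $B_R$ with probability $O(\delta)$. So outgoing touches have mean at most $C\delta P_z[H_Q<\infty]$, and $\sum_QP_z[H_Q<\infty]\le C/\delta$. The number of excursions from $B_{3R/2}$ to $B_{2R}^c$ also has a geometric tail. From $\partial B_{3R/2}$, the walk reaches $Q$ no later than $B_R$ with probability $O(\delta^2)$. This follows from \eqref{entr}, because from $Q$ it enters $B_R$ within the double of $Q$ with probability at least $c$. So incoming touches of $Q$ have mean $O(\delta^2)$.

Distinct touches, at the same or at different radii $4^iR_0$, do not overlap in time. Sum over their orders and use the Markov property at their ends. This shows that (d) fails for all $M$ radii with probability at most $(2M)!\,C^{2M}\delta^M$. Take $M\ge(A+3)/\nu'$. Then, outside probability $CK^{-A-3}$, conditions (a)--(d) hold for one of boundedly many deterministic triples $(R,R',R'')$. Fix such a triple.

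\emph{Step 4: rebuilding the walk.} Suppose that $x$ is pivotal and (a)--(d) hold. From each of the $k=N(R,R')$ excursions remove its \emph{core}, the part between its first and last visits to $B_R$. This leaves outer pieces $\omega_0,\dots,\omega_k$, with $2k$ tips on $\partial B_R$. The \emph{leg} of a tip is the part of its outer piece from the tip until it first leaves $B_{2R}$. By (d), every visit of an outer piece to the $2\delta R$-neighbourhood of a tip belongs to the leg of that tip. In particular, the tips are $2\delta R$ apart.

Let $\mathcal O$ be the trace of the outer pieces minus the holes. By (a), only holes centred outside $B_{2R''}$ matter here. These are determined by the marks outside $B_{2R''}$ and by the outer pieces, regardless of their order and orientation. Since $x$ is pivotal, $\mathcal O$ contains no crossing. Colour a tip red if it is joined to $S$ in $\mathcal O$, and blue otherwise.

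Some crossing avoids all holes except the one at $x$, and its part up to the first visit to $B_{2R'}$ lies in $\mathcal O$. By (b), every excursion from $B_{2R'}$ to $B_{R''}^c$ visits $B_R$, so the endpoint of this part is joined to a tip in $\mathcal O$. Hence there is a red tip. In the same way, some tip is joined to $S'$, and it is blue.

Reorder and reverse $\omega_1,\dots,\omega_{k-1}$ as follows. First come the pieces with two red tips. Then come those with both colours, oriented alternately red to blue and blue to red. Last come those with two blue tips. Pair the end of each piece with the start of the next. At most three pairs have two colours. Declare them special, together with one pair containing a red tip and one containing a tip joined to $S'$. Insert any family from Lemma~\ref{l:conn}, and erase all marks in $B_{2R''}$.

In the new configuration $x$ is guarded. Each strand is adjacent to $\mathcal O$ only along the legs of its own tips. So, with the hole at $x$, the cluster of $S$ gains only parts of strands with red tips, and there is no crossing. Without that hole, the special paths complete a crossing. Thus $x$ is pivotal.

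Given the outer pieces, the old cores have total weight at most $(C/(\delta R))^k$, by the bound on $g$. The rearrangement preserves weights and is at most $2^kk!$-to-one. The inserted paths are exactly the cores of the new walk, so they can be read off from it. Finally, $B_{2R''}$ has no marks with probability at least $1/2$. Therefore
\[
P[x\text{ pivotal, (a)--(d)}]\le C\delta^{-C(k_0)}K^{2\nu C_1}P[x\text{ pivotal and guarded}].
\]
For small $\nu'$ the factor is at most $CK^{1/50}$. Summing over the triples proves \eqref{AG}.
\end{proof}

As a first application, we control the growth of $a$. Let $\ell^-_\eps$ and $\ell^+_\eps$ be the minimum and the maximum of $d_{[0,n]}(s,t)$ over $s\le\eps n$ and $t\ge n-\eps n$, viewed as functions of an $n$-step path. Clearly,
\begin{equation}\label{ell}
|E\ell^\pm_\eps-a(n)|\le2b(\eps n).
\end{equation}
The records used below resemble the regular scales of \cite{BH}.

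\begin{lemma}\label{l:growth}
We have $b(n)\le Ca(n)$, and $b(m)\le C(m/n)^{1/8}b(n)$ for $m\le n$.
\end{lemma}

\begin{proof}
Call $n$ a record if $b(m)\le(m/n)^{1/8}b(n)$ for all $m\le n$. There are infinitely many records, as $b(n)\ge c\sqrt n$. For a large record $n$, cut $[0,n]$ into $j$ blocks of length $m$. By \eqref{tail}, $b(n)\le ja(m)+Cb(m)\log j$. So $a(m)\ge b(n)/(2j)$ for a large absolute $j$. By \eqref{ell}, \eqref{tail} and the Paley--Zygmund inequality, there are absolute $\eps,c,p$ such that the pattern $\{\ell^-_\eps\ge cb(n)\}$ of length $m$ has probability at least $p$.

Fix a large $K$ and let $N\ge K^4n$. With high probability $|X_N|\ge K^{7/4}\sqrt n$. Then every path from $0$ to $X_N$ has $K^{3/4}/2$ disjoint subpaths of diameter $K\sqrt n$ in $B(K^{7/4}\sqrt n)$. Proposition~\ref{p:pattern} gives
\[
a(N)\ge c'K^{3/4}b(n)>K^{1/2}b(n).
\]
So each large record $n$ is followed by another one in $(n,K^4n]$. Since $b$ is monotone and subadditive, both claims follow.
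\end{proof}

Consequently, for absolute $\eps_0,p_0$ and all large $n$,
\begin{equation}\label{long}
P[\ell^-_{\eps_0}\ge a(n)/4]\ge p_0 .
\end{equation}
Also, for each $\eps$, if $n$ is large and $n'/n<1$ is close enough to $1$, then
\begin{equation}\label{cont}
a(n')\le(1+C\eps^{1/8})a(n).
\end{equation}
Indeed, with probability close to one, $X[n',n]$ is at distance more than $1$ from $X[0,n-\eps n]$. On this event, $d_{[0,n']}(0,n')\le d_{[0,n]}(0,n)+\Delta([n-\eps n,n])$.

\section{The scaling limit for finitely many walks}\label{s:limit}

In this section we prove Theorem~\ref{t:walk}(i). By \eqref{tail} and Lemma~\ref{l:growth}, the modulus of continuity of $\dd_n$ at time scale $\tau\ge1/n$ has mean at most $C\tau^{1/10}$. So $(X^{(n)},\dd_n)$ is tight, and $\dd_n$ is uniformly integrable when $k=1$. By Lemma~\ref{l:glue}, every limit point $(W,\dd)$ has $\dd(s,t)=0$ whenever $W_s=W_t$.

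A \emph{scheme} consists of a convention, an orthogonal matrix $O$ and a sequence of values of $n$. We require that along this sequence, for a single walk and all rational $\tau,\eps\in(0,1]$:
\begin{itemize}
\item $a(\tau n)/a(n)$ converges to some $\alpha(\tau)$;
\item $(OX^{(n)},\dd_n)$ converges in law;
\item $\ell^+_\eps(X[0,\tau n])/a(n)$ converges in law jointly with $OX^{(n)}[0,\tau]$.
\end{itemize}
Every sequence has such a subsequence.

We compare two schemes. The first has $O=\mathrm{Id}$, and the second carries primes. Let $G_1(W)=E[\dd'\mid W]$ for a single path, and let $G$ be the gluing of $G_1(W^1),\dots,G_1(W^k)$. For $k=1$ we have $G=G_1$. Let $f_{\tau,\eps}$ be the conditional expectation, given the limiting path, of the limit of $\ell^+_\eps/a(n)$ in the second scheme. It is invariant under time reversal. Pass to the limit in the corresponding inequality for the walk and use the independence of increments. This shows that for each fixed $v$, almost surely, on each component of $\mathbb T$,
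\begin{equation}\label{local}
G(s,t)\le f_{\tau,\eps}(W[v,v+\tau])\quad\text{for }s\in[v,v+\eps\tau],\ t\in[v+\tau-\eps\tau,v+\tau].
\end{equation}
By continuity and compactness, almost surely,
\begin{equation}\label{unif}
\sup\{G(s,t):|W_s-W_t|\le\eta\}\to0\quad\text{as }\eta\to0 .
\end{equation}
Put $\tau_j=100^{-j}$ and $r_j=10^{-j}\sqrt n$.

\begin{proposition}\label{p:comp}
Suppose that $\alpha'(\tau_j)\le\lambda\alpha(\tau_j)$ for all $j$ in a set $\mathcal J$ of upper density at least $1/2$. Let $(W,\dd)$ be a limit point for $k$ walks along the first scheme. Then, almost surely, $G\le\lambda\dd$, and $\dd(s,t)>0$ whenever $W_s\ne W_t$.
\end{proposition}

We shall show that a Lipschitz constant larger than $\lambda$ can always be improved. This is the strategy of Gwynne and Miller \cite{GM} for the Liouville metric. Here, Proposition~\ref{p:pattern} replaces their analysis of geodesics. We first check that every point is surrounded by patterns on most scales. The intervals of generation $j$ are the $100$-adic intervals of length $\tau_j$ in $\mathbb T$.

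\begin{lemma}\label{l:scales}
Fix $k,p,\eps$. There are $j_0,C_2$ with the following property. Let $J$ be large, $n\ge n_0(J)$, and let $\cP_j$ be patterns of length $\tau_jn$ and probability at least $p$. Then with probability $1-2^{-J}$, for every $x\in\frac12r_J\Z^3$ within distance $r_J$ of the trace:
\begin{itemize}
\item[(i)] for all but $J/20$ indices $1\le j\le J$, every path in the trace from $B(x,r_j/2)$ to $\partial B(x,r_j)$ $\eps$-traverses an occurrence of $\cP_{j+j_0}$;
\item[(ii)] the family $\cT_x$ of intervals of generations $j\le J$ during which a walk visits $B(x,r_j)$ has at most $C_2J$ members.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{range}, we need only consider $10^{4J}$ points $x$. Fix one. A path as in (i) has a subpath of diameter $r_j/100$ in the concentric half of one of boundedly many balls of radius $r_j/20$ centred on $\partial B(x,3r_j/4)$. Call such a ball \emph{bad} if some path of this diameter in its concentric half traverses no occurrence of $\cP_{j+j_0}$ lying in the ball. Choose one ball $Q_j$ for each $j$, which can be done in $C^J$ ways. Let $Q_j'$ be its double.

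Run the walks forever, and record their successive visits to distinct spheres $\partial B(x,r_j)$, $0\le j\le J+1$. Each of these steps goes outwards, or to infinity, with conditional probability at least $4/5$. During a step from the $j$th sphere, two quantities have uniformly exponential conditional tails: the number of excursions from some $Q_i$ to $(Q'_i)^c$, and the time spent in $B(x,r_0)$ divided by $r_j^2$. So for large $M$, except with probability $e^{-cMJ}$, the number of steps and the sums of these two quantities are all at most $MJ$. Fix $M$ so that this error beats the union bounds above.

The number of members of $\cT_x$ of generation $j\ge1$ is at most twice the number of excursions from $B(x,r_j)$ to $\partial B(x,r_{j-1})$, plus $r_j^{-2}$ times the time spent in $B(x,r_{j-1})$. Summing over $j$ gives (ii).

For (i), ignore the at most $2k$ indices for which $Q'_j$ contains some $X^i_0$ or $X^i_n$. Ignore also the at most $J/50$ indices with more than $50M$ excursions. Let $\mu_j$ be the law of an excursion started from $\bar e_{Q_j}$. Let $\eta$ bound the probability that some subfamily of $50M$ independent $\mu_j$-excursions makes $Q_j$ bad. The order of all the excursions is coded by a word of length $O(MJ)$ in a fixed alphabet, which lists the steps and the entrances. For a given word, \eqref{entr} and the Markov property bound the joint law of the excursions by $C^{MJ}$ times the product of the $\mu_j$. So the probability of $J/40$ remaining bad balls is at most $C^{MJ}\eta^{J/40}$.

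Finally, $\eta$ is as small as we like when $j_0$ is large. Indeed, by \eqref{entr}, a single walk started just outside $Q_j'$ makes exactly $m$ excursions with joint law at least $c^{m+1}\mu_j^{\otimes m}$. Proposition~\ref{p:pattern} applies to this walk with $K=10^{j_0-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:comp}]
Couple the walks so that $(X^{(n)},\dd_n)\to(W,\dd)$ almost surely. Lengths of paths are divided by $a(n)$. We first let $n\to\infty$, and then $J\to\infty$ along values with $|\mathcal J\cap[1,J]|\ge2J/5$. Our good events have probability $1-C2^{-J}$ for large $n$. Thus, almost surely, for all large such $J$ they occur for infinitely many $n$. By \eqref{unif}, we may evaluate $G$ at sites of the trace, up to errors $o(1)$.

\emph{Step 1: diameters.} Let $\cT$ be a family of at most $C_2J$ intervals of generations at most $J$, closed under taking parents. Let $\partial\cT$ consist of the children of its members that are not in $\cT$; these intervals do not overlap. By \eqref{local} and Lemma~\ref{l:growth},
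\[
\sum_{I\in\cT}\frac{\diam_GI}{\alpha'(|I|)}\le C\sum_{I\in\partial\cT}\frac{f_{|I|,1}(W[I])}{\alpha'(|I|)} .
\]
The terms on the right are independent. They have uniformly bounded exponential moments, by \eqref{tail} and Jensen's inequality. There are at most $C^J$ families $\cT$. So with probability $1-2^{-J}$, the left side is at most $C'J$ for all of them. The same holds for $\dd_n$ and $\alpha$, using $\Delta$ in place of $f$.

Apply this to $\cT_x$. For all but $J/20$ indices $j$, the visits to $B(x,r_j)$ are covered by $C$ intervals, each of $G$-diameter at most $C\alpha'(\tau_j)$ and $\dd_n$-diameter at most $C\alpha(\tau_j)$. The endpoints of any path in the trace inside $B(x,r_j)$ then satisfy
\begin{equation}\label{seg}
G\le C\alpha'(\tau_j),\qquad\dd_n\le C\alpha(\tau_j).
\end{equation}
Hence each $x$ has an index $j(x)\in[J/10,J]$ with $j(x)+j_0\in\mathcal J$, for which both \eqref{seg} and the property in Lemma~\ref{l:scales}(i) hold.

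\emph{Step 2: a finite Lipschitz constant.} Let $\dd(s,t)<\infty$. Cut a geodesic between the corresponding sites into segments, as follows. Take the grid point $x$ nearest to the current site, and follow the geodesic until it hits $\partial B(x,r_{j(x)})$. By \eqref{seg}, the $G$-increment of the last, incomplete segment tends to $0$ as $J\to\infty$.

Use the patterns \eqref{long}. A complete segment has length at least $\alpha(\tau_{j+j_0})/5$. Its $G$-increment is at most
\[
C\alpha'(\tau_j)\le C'\alpha'(\tau_{j+j_0})\le C'\lambda\alpha(\tau_{j+j_0}).
\]
Summing gives $G\le C\dd$ with a deterministic $C$. If $W_s\ne W_t$, there is a complete segment for large $J$, so $\dd(s,t)>0$.

\emph{Step 3: shortcuts.} Let $\lambda_*$ be the infimum of the constants $C$ with $G\le C\dd$ a.s. Suppose that $\delta=(\lambda_*-\lambda)/4>0$. Fix a rational $\eps$, small in terms of $\delta$ and $\lambda_*$. For $i\in\mathcal J$ and $\tau=\tau_i$, take a rational $\tau'<\tau$ close to $\tau$, and put $f=f_{\tau',2\eps}$. Approximate $f$ in $L^1$ by a bounded, uniformly continuous $\Phi\ge0$, invariant under translations and time reversal. For a path $w$ of duration $\tau$, let
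\[
\bar\Phi(w)=\frac1{\tau-\tau'}\int_0^{\tau-\tau'}\Phi(w[v,v+\tau'])\,dv .
\]
Let $\cP_i$ consist of the $\tau n$-step paths for which, with $\bar\Phi$ evaluated on the rescaled path,
\begin{equation}\label{short}
\lambda_*\ell^-_\eps/a(n)-\bar\Phi\ge\delta\alpha(\tau).
\end{equation}
By \eqref{ell} and \eqref{cont}, the left side has mean at least $2\delta\alpha(\tau)$, if both approximations are good enough and $n$ is large. Its positive part has second moment at most $C\lambda_*^2\alpha(\tau)^2$. So $\cP_i$ has probability at least $p=c\delta^2/\lambda_*^2$. This bound, and therefore $j_0$, does not depend on $i$, $\tau'$ or $\Phi$. For $i\notin\mathcal J$, let $\cP_i$ contain all paths.

Suppose a path $\eps$-traverses an occurrence of $\cP_i$, $i\in\mathcal J$, with time interval $[t,t+\tau]$, between the times $s_1$ and $s_2$. By Fubini's theorem, \eqref{local} holds for almost every $v$. Averaging it over $v\in[t,t+\tau-\tau']$ gives
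\[
G(s_1,s_2)\le\bar\Phi(W[t,t+\tau])+2\omega(\tau-\tau')
+\frac1{\tau-\tau'}\sum_{l\le k}\int_0^{1-\tau'}|f-\Phi|(W^l[v,v+\tau'])\,dv,
\]
where $\omega$ is the modulus of continuity of $G$. The last two terms do not depend on $t$. Given $J$, choose first $\tau'$ and then $\Phi$ so that, with probability $1-2^{-J}$, their sum is at most $\delta\alpha(\tau)/4$ for all $i\in\mathcal J$ up to $J+j_0$. By \eqref{short}, for large $n$, $G(s_1,s_2)$ is then at most $\lambda_*$ times the length of the traversal, minus $\delta\alpha(\tau)/2$.

Repeat the decomposition of Step~2 with these patterns. By \eqref{seg}, a complete segment has length $\ell\le C\alpha(\tau_{j+j_0})$. Before and after its traversal, use $G\le\lambda_*\dd_n+o(1)$. The $G$-increment of the segment is thus at most
\[
\lambda_*\ell-\delta\alpha(\tau_{j+j_0})/4\le(\lambda_*-\delta')\ell,
\]
where $\delta'\in(0,\lambda_*)$ does not depend on $J$. Summing gives $G\le(\lambda_*-\delta')\dd$ a.s., a contradiction.
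\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walk}(i)]
Let $k=1$. Since $EG(0,1)=E\dd(0,1)=1$, the hypothesis of Proposition~\ref{p:comp} cannot hold with $\lambda<1$. Neither $\alpha$ nor the law of $\dd$ depends on $O$, so we may exchange the two schemes. Hence, for $\lambda>1$, the set $\{j:\alpha'(\tau_j)\ge\lambda\alpha(\tau_j)\}$ has upper density less than $1/2$. The hypothesis therefore holds for every $\lambda>1$, and $G\le\dd$.

In particular, $E\dd'(s,t)\le E\dd(s,t)$ for all $s,t$, and by symmetry equality holds. So $\dd=G_1(W)$ a.s. As the schemes are arbitrary, all limit points are given by one function $\Psi$. Taking a general $O$ in the second scheme gives $\Psi(O^{-1}W)=\Psi(W)$.

For general $k$, the proposition again gives $G\le\dd$, and the positivity statement. Conversely, $\dd$ is bounded by $\Psi(W^i)$ on each component and vanishes at intersections. So $\dd\le G$.
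\end{proof}

\section{The exact order of the distance}\label{s:power}

We now prove Theorem~\ref{t:walk}(ii), starting with a weaker statement.

\begin{lemma}\label{l:rv}
The sequence $a$ is regularly varying, with an index $\theta\in(1/2,5/6]$ that does not depend on the convention.
\end{lemma}

\begin{proof}
Suppose that $m/n\to\tau\in(0,1)$ and $a(m)/a(n)\to\alpha$. Put $W'_t=\tau^{-1/2}W_{\tau t}$. Since $\inf_{t\ge\tau}\Psi(W)(0,t)>0$, for small $s$ the geodesics from $X_0$ to $X_{sn}$ avoid $X[m,n]$. Therefore $\Psi(W)(0,s)=\alpha\Psi(W')(0,s/\tau)$ for small $s>0$, and both sides are positive. This determines $\alpha$ in terms of $\tau$ and $\Psi$, which proves regular variation.

For traversed edges, $a(n)$ is at least the expected number of $j<n$ with $X[0,j]\cap X[j+1,n]=\emptyset$. This is of order $n^{1-\zeta}$ with $\zeta<1/2$ \cite{Law96,Law98}, so $\theta>1/2$. The loop erasure of the walk stopped on leaving $B(R)$ has mean length at most $R^{5/3+o(1)}$ \cite{Shi18}. With \eqref{long} and Proposition~\ref{p:pattern}, this gives $\theta\le5/6$.
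\end{proof}

To remove the slowly varying factor, we compare $X$ with a walk $X'$ that makes $l^2$ times as many steps, uniformly in the integer $l\ge1$. Put $Y_t=X'_{l^2t}/l$. Below, $m$ and $K$ are powers of $2$.

We first define couplings of $X[0,m]$ and $Y[0,m]$. Fix a fundamental parallelepiped $F$ of the even sublattice of $\Z^3$, and let $[y]$ be the point of this sublattice with $y-[y]\in F$. Given $v\in F$, call the event $X_m=[Y_m+v]$ a \emph{match}. By the local central limit theorem, a coupling that maximises the probability of a match fails with probability at most $Cm^{-1/3}$, uniformly in $l$ and $v$.

We construct such maximal couplings $\pi_{m,v}$ recursively. To obtain $\pi_{2m,v}$, run $\pi_{m,v}$ and, after a match, run $\pi_{m,v'}$ with $v'=Y_m+v-X_m$. Keep the part of this law on which both halves match. Couple the two remaining marginal measures so as to maximise the probability of a match. Two properties follow.
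\begin{itemize}
\item Up to total variation $CKm^{-1/3}$, $\pi_{Km,v}$ is a concatenation of $K$ couplings $\pi_{m,\cdot}$, all of which match.
\item Under $\pi_{m,v}$ we have $\sup_{t\le m}|X_t-Y_t|\le m^{0.46}$ with probability $1-Cm^{-1/5}$. To see this, use the first property with blocks of length about $m^{0.9}$, and \eqref{range}.
\end{itemize}

Fix $m_0$. Let $d(s,t)$ be the distance in the trace of $X[0,m]$. Let $d'(s,t)$ be the graph distance in the trace of $Y[0,m]$, multiplied by $a(m_0)/a(l^2m_0)$. We say that $\mathrm H(m,K,\lambda)$ holds if, for every $v$, with $\pi_{m,v}$-probability at least $1-K^{-2}$,
\[
d\le\lambda d'+K^{-1/10}a(m)\quad\text{and}\quad d'\le\lambda d+K^{-1/10}a(m)\quad\text{on }[0,m]^2 .
\]
Taking expectations and using \eqref{tail}, we see that for $\lambda\in[1,2]$ and large $K$ this implies
\begin{equation}\label{ratio}
\lambda^{-1}-CK^{-1/10}\le\frac{a(l^2m)\,a(m_0)}{a(m)\,a(l^2m_0)}\le\lambda+CK^{-1/10}.
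\end{equation}

\begin{lemma}\label{l:step}
There are $C_3,c_3>0$, independent of $l$ and $m_0$, such that for $K\ge C_3$, $m\ge K^{C_3}$ and $\lambda\in[1,2]$, $\mathrm H(m,K,\lambda)$ implies $\mathrm H(Km,2K,\lambda+K^{-c_3})$.
\end{lemma}

\begin{proof}
Let $N=Km$. Cut $[0,N]$ into blocks of length $m$, and these into sub-blocks of length $\ell=K^{-1/10}m$. Call a block bad if the inequalities in $\mathrm H(m,K,\lambda)$ fail for its own traces. A \emph{junction} of a walk is a sub-block that comes within one lattice step of another block of that walk.

We discard events of probability $O(K^{-3})$. We write $\lesssim$ for inequalities up to a factor $K^\eta$, where $\eta>0$ is as small as we like if $C_3$ is large. There are at most three bad blocks, and $\sup|X-Y|\le N^{0.46}$. We claim that:
\begin{itemize}
\item[(a)] blocks have $d$-diameter $\lesssim a(m)$, and sub-blocks have $d$-diameter $\lesssim K^{-\theta/10}a(m)$;
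\item[(b)] if $|X_s-X_t|\le3N^{0.46}$, then $d(s,t)\lesssim K^{-\theta/10}a(m)$;
\item[(c)] a path $\gamma$ in the trace, of length $|\gamma|$, meets $\lesssim1+|\gamma|/a(m)$ blocks;
\item[(d)] each block contains $\lesssim K^{1/20}$ junctions.
\end{itemize}
By \eqref{ratio}, the same statements then hold for $Y$ and $d'$.

Claim (a) follows from \eqref{tail} and regular variation. Claim (b) follows from (a) and Lemma~\ref{l:glue}. For the others, note that the number of consecutive time intervals of length $R^2$ during which the walk visits a given ball of radius $R$ has a geometric tail. So every ball of radius $R\ge\sqrt\ell$ meets $\lesssim R^2/\ell$ sub-blocks, and every ball of radius $\lesssim\sqrt m$ meets $\lesssim1$ blocks. By \eqref{long} and Proposition~\ref{p:pattern}, each path of diameter $\sqrt m$ has length $\gtrsim a(m)$. This gives (c).

For (d), tile space with cubes of side $\sqrt\ell$. Let $\mathcal Q$ be the set of cubes within one step of a given block. A ball of radius $R\ge\sqrt\ell$ meets $\lesssim\min(R^2,m)/\ell$ of them. So a walk from any starting point visits on average $\lesssim\sqrt{m/\ell}=K^{1/20}$ cubes of $\mathcal Q$. By the Markov property, this number has an exponential tail on that scale. Apply this to the walk after the block. Each cube is near $\lesssim1$ sub-blocks, and each block is near $\lesssim1$ other blocks, so (d) follows.

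Now follow a $d$-geodesic $\gamma$ from $X_s$ to $X_t$. Whenever it meets the range of a junction or of a bad block, jump to its last visit to that range. Each range is used at most once. So there are $\lesssim K^{1/20}(1+|\gamma|/a(m))$ jumps, at most three of them across bad blocks. Each stretch between jumps lies in the trace of a single good block. Bound $d'$ by the hypothesis on the stretches, by (a) on the jumps, and by (b) on the single steps between them. We get
\[
d'(s,t)-\lambda|\gamma|\lesssim K^{1/20-\theta/10}|\gamma|+a(m).
\]
Since $\theta>1/2$ and $a(N)\ge K^{1/2}a(m)$, this gives one of the required inequalities. The other follows by exchanging the two walks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walk}(ii)]
Fix a large $K_0$. If $m_0$ is large, then $\mathrm H(m_0,K_0,1)$ holds for all $l$. Indeed, along any sequence with $m_0\to\infty$, the two rescaled walks have the same limit. By part~(i), so do their normalised distances.

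Put $K_{i+1}=2K_i$ and $m_{i+1}=K_im_i$. Lemma~\ref{l:step} gives $\mathrm H(m_i,K_i,1+CK_0^{-c_3})$ for every $i$. Let $i\to\infty$ in \eqref{ratio}, using $a(l^2m_i)/a(m_i)\to l^{2\theta}$. For all $l$, we obtain
\[
\frac{a(l^2m_0)}{(l^2m_0)^\theta}=\big(1+O(K_0^{-c_3})\big)\frac{a(m_0)}{m_0^\theta}.
\]
By regular variation, the upper and lower limits of $a(n)/n^\theta$ are those along $n=l^2m_0$. They are therefore positive and finite, and their ratio is $1+O(K_0^{-c_3})$. Let $K_0\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

The norm $\sigma_u$ is defined by sending the distance to infinity with $u$ fixed. Theorem~\ref{t:walk} describes distances of order $L=1/u$ as $u\to0$. In this section we exchange the two limits.

For $x\in\mathbb R^3$, let $x^u$ be the point of $\I^u$ closest to $\lfloor Lx\rfloor$, with ties broken in a translation invariant way. Set
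\[
T_u(x,y)=L^{-2\theta}\rho_u(x^u,y^u),\qquad\hat\sigma_u=u^{2\theta-1}\sigma_u .
\]
By \cite[Theorem 1.1 and Remark 1.4]{CP}, and \cite{HPR} for traversed edges, $T_u(0,tx)/t\to\hat\sigma_u(x)$ a.s. as $t\to\infty$. By subadditivity and Fatou's lemma,
\begin{equation}\label{subadd}
\hat\sigma_u(\lfloor Ly\rfloor/L)\le ET_u(0,y).
\end{equation}

\begin{lemma}\label{l:mom}
Uniformly in $u\le1$, we have $\|T_u(x,y)\|_4\le C(1+|x-y|)$. Moreover, for $1/M\le\eta\le1$,
\begin{equation}\label{chain}
\Big\|\sup_{|x|\le3M,\ |x-y|\le\eta M}T_u(x,y)\Big\|_4\le C\eta^{1/4}M .
\end{equation}
\end{lemma}

\begin{proof}
Let $R=ML$; we discard events of probability $Ce^{-M^c}$. Between $cM$ and $CM$ trajectories enter $B(R)$. The visits of each one to $B(R)$ are covered by at most $M$ pieces of duration $R^2$, which start in $B(R)$ at stopping times. Apply \eqref{range} to the first $M^{-1/4}R^2$ steps of each piece. It follows that each piece has a subset in $B(2R)$ of capacity at least $M^{-1/4}R$.

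By \eqref{hit}, any other trajectory hits two given pieces during its first $CR^2$ steps with probability at least $cM^{-1/2}$. So every two pieces are linked in this way. By \eqref{tail}, $\I^u\cap B(R)$ has $\rho_u$-diameter at most $CMb(R^2)\le CM^3L^{2\theta}$. Also, $\I^u$ meets $B(R/2)$, so $x^u\in B(R)$ for $|x|\le2$.

Hence $\sup_{|x|,|y|\le2}T_u(x,y)$ has bounded moments, and the triangle inequality gives the first claim. Dyadic chaining gives \eqref{chain}, as the scale $s\le\eta M$ contributes $Cs(M/s)^{3/4}$.
\end{proof}

We need a decoupling inequality in the spirit of \cite{PT}, with an error that depends on the radius $R$ only through $uR$.

\begin{lemma}\label{l:dec}
Let $Q_1,Q_2$ be balls of radius $R$ whose centres are at distance $R'\ge\Lambda R$, where $\Lambda$ is large. Let $E_i$ be an increasing event that depends on the trace in $Q_i$. Then, with $u'=(1+C/\Lambda)u$,
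\[
P^u[E_1\cap E_2]\le P^{u'}[E_1]\,P^{u'}[E_2]+C\exp(-cuR/\Lambda^2).
\]
\end{lemma}

\begin{proof}
Consider the excursions from $Q_i$ to distance $R'/3$ from its centre. Condition on the past, and on the next excursion starting in $Q_i$. Its starting law is then at most $(1+C/\Lambda)\bar e_{Q_i}$. This follows from \eqref{entr}, because forbidding a prior visit to the other ball removes a fraction $O(1/\Lambda)$ of the entrance mass. The same bound holds for the first excursion of a trajectory.

So we can obtain the excursions by rejection sampling from two independent i.i.d.\ sequences of excursions, started from $\bar e_{Q_1}$ and $\bar e_{Q_2}$. Each rejection, and each return of a trajectory, has conditional probability $O(1/\Lambda)$. By Chernoff's bound, up to the stated error, at most $(1+C'/\Lambda)u\capa Q_i$ terms of the $i$th sequence are used. Up to the same error, this is less than an independent Poisson variable $N_i$ of mean $u'\capa Q_i$. The first $N_i$ terms have the law of the first excursions of the trajectories that enter $Q_i$ at level $u'$. They are independent for $i=1,2$, and the claim follows.
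\end{proof}

Let $p_u(R,v)$ be the probability that $\I^u$ contains a path of length less than $vR$ which starts in $B(R)$ and whose endpoints are at distance at least $R$. This event is increasing and depends only on the trace in $B(3R)$. The following renormalisation is of the type used in \cite{DRS}.

\begin{lemma}\label{l:ren}
For each $\eta\in(0,1)$ there are $p_\eta,M_\eta>0$ and a sequence $t_j\to\infty$ with the following property. If $u\le1$, $uR\ge M_\eta$ and $p_{(1+\eta)u}(R,v)\le p_\eta$, then $p_u(t_jR,(1-\eta)v)\le2^{-j}$ for all $j$. In particular, $\sigma_u(x)\ge(1-\eta)v|x|$.
\end{lemma}

\begin{proof}
Let $\Lambda_j=2^j\Lambda_0$. Starting from $R_0=R$, $v_0=v$ and $u_0=(1+\eta)u$, set
\[
R_{j+1}=\Lambda_j^2R_j,\qquad v_{j+1}=(1-C/\Lambda_j)v_j,\qquad u_{j+1}=u_j/(1+C/\Lambda_j).
\]
For large $\Lambda_0$ we have $v_j\ge(1-\eta)v$ and $u_j\ge u$ for all $j$. Let $p_j=p_{u_j}(R_j,v_j)$.

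A path counted in $p_{j+1}$ crosses $R_{j+1}/(R_j+2)$ disjoint shells of width $R_j$ around its starting point. At least $20\Lambda_j$ of these crossings are shorter than $v_jR_j$. So two short crossings start at distance at least $10\Lambda_jR_j$. A union bound and Lemma~\ref{l:dec} give
\[
p_{j+1}\le C\Lambda_j^{12}\big(p_j^2+\exp(-cuR_j/\Lambda_j^2)\big).
\]
Take $\Lambda_0$ large, $p_\eta=\Lambda_0^{-13}$, and then $M_\eta$ large. By induction, $p_j\le\Lambda_j^{-13}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1: the local limit.} Consider the first $\tau L^2$ steps after entrance of the trajectories that hit $B(ML)$. Their trace agrees with $\I^u$ in $B(ML)$ with probability tending to one as $\tau\to\infty$, uniformly in $u$. As $u\to0$, their number converges to a Poisson variable, and their rescaled starting points become uniform on the sphere. By Theorem~\ref{t:walk}, the rescaled paths converge jointly with the distance in their trace divided by $L^{2\theta}$. The limiting law is invariant under rotations.

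The limiting distance is continuous, and positive between distinct points. So for some $v>0$ and all small $u$,
\[
p_{3u/2}(M_{1/2}L,vL^{2\theta-1})\le p_{1/2}.
\]
Lemma~\ref{l:ren} now has two consequences. First, $\hat\sigma_u(x)\ge v|x|/2$. Second, by Lemma~\ref{l:mom}, for fixed $y$ the geodesics defining $T_u(0,y)$ stay in $B(ML)$ with probability tending to one as $M\to\infty$, uniformly in small $u$.

Thus, outside an event of arbitrarily small probability, $T_u(0,y)$ is determined by the finite family of walks above. The point of the limiting Brownian traces closest to a given point is a.s.\ unique. Hence $T_u(0,y_u)$ converges in law whenever $y_u\to y$, and the limit depends only on $|y|$. By Lemma~\ref{l:mom},
\[
ET_u(0,y_u)\to m(|y|)
\]
for a subadditive function $m$ with $m(t)\le C(1+t)$. Let $\kappa=\inf_{t>0}m(t)/t=\lim_{t\to\infty}m(t)/t$. By \eqref{subadd}, the norms $\hat\sigma_u$ are uniformly bounded on the unit sphere, and
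\begin{equation}\label{upper}
\limsup_{u\to0}\hat\sigma_u(x)\le\kappa|x| .
\end{equation}
In particular, $\kappa\ge v/2>0$.

\emph{Step 2: a uniform law of large numbers.} We claim that for every unit vector $x$,
\begin{equation}\label{lln}
\lim_{t\to\infty}\limsup_{u\to0}E\big|T_u(0,tx)/t-\kappa\big|=0 .
\end{equation}
Choose $s$ with $m(s)/s$ close to $\kappa$. Bound $T_u(0,tx)$ by the sum of the variables $T_u(isx,(i+1)sx)$, $i<t/s$, and a remainder of bounded mean. By Step~1, each of these variables is determined, outside a small probability, by the trajectories that hit a ball of radius $ML$. The $i$th and the $j$th balls are hit by a common trajectory with probability $O(M^2/(s|i-j|))$. By the Poisson structure and Lemma~\ref{l:mom}, the covariances tend to zero as $|i-j|\to\infty$, uniformly in small $u$. This proves \eqref{lln} for the positive part of $T_u(0,tx)/t-\kappa$. The negative part follows because $m(t)\ge\kappa t$.

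\emph{Step 3: the lower bound.} Fix $\eta\in(0,1)$. Take a finite $\eta'$-net of $B(3)$, with $\eta'$ small in terms of $\eta$ and $p_\eta$. Apply \eqref{lln} to $T_u(Mx,My)$ for all $x,y$ in the net, and pass to arbitrary points by \eqref{chain} and Markov's inequality. For a large fixed $M\ge2M_\eta$ and all small $u$, this gives
\[
p_u\big(ML,(1-\eta)\kappa L^{2\theta-1}\big)\le p_\eta .
\]
By Lemma~\ref{l:ren}, $\sigma_{u/(1+\eta)}(x)\ge(1-\eta)^2\kappa u^{1-2\theta}|x|$. Letting $u\to0$ and then $\eta\to0$ yields $\liminf_{u\to0}\hat\sigma_u(x)\ge\kappa|x|$.

With \eqref{upper}, this shows that $\hat\sigma_u(x)\to\kappa|x|$ for every $x$. Pointwise convergence of norms is uniform on the unit sphere, which completes the proof.
\end{proof}

\end{document}
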